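\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ocy}{\omega_{\rm CY}}
\newcommand{\oref}{\omega^{\rm ref}_T}
\newcommand{\ofs}[1]{\omega_{{\rm FS},#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Locally minimizing closed geodesics]{Locally minimizing closed geodesics on simply connected Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every family of Calabi-Yau complete intersections of dimension at least three in projective space, such as the quintic threefolds, has an open set of members whose Ricci-flat metric has a locally length minimizing closed geodesic. For hypersurfaces of dimension at least four, the number of such geodesics is unbounded.
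\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the closed geodesics of the Ricci-flat K\"ahler metrics that Yau \cite{Ya} constructed on compact Calabi-Yau manifolds. We call a nonconstant closed geodesic \emph{locally minimizing} if no loop uniformly close to it is shorter. When the fundamental group is nontrivial, one finds such geodesics by minimizing length in a free homotopy class. On a simply connected manifold their existence depends on the details of the metric, which is not explicit.

The study of this problem predates the metrics themselves. In 1973 Bourguignon-Yau \cite{BY} showed that the curvature of a Ricci-flat K3 surface must vanish along any closed geodesic with nonnegative second variation, and Bourguignon \cite[Th\'eor\`eme 2.9]{Bo} then proved that K3 surfaces have no locally minimizing closed geodesics. On the other hand, Gao-Douglas \cite{GD} were led by the winding states of the nonlinear sigma model to conjecture that Calabi-Yau manifolds, and in particular quintic threefolds, do have them. This prompted the work of Lye \cite{Ly} on Kummer surfaces, and of Oliveira \cite{Ol}, who located closed geodesics of index one and two on collapsing K3 surfaces. To our knowledge, the following basic question has remained open in every complex dimension $n\geq3$:

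\smallskip
\emph{Is there a compact simply connected Calabi-Yau manifold with a locally minimizing closed geodesic?}
\smallskip

Our main theorem answers it affirmatively.

\begin{theorem}\label{main}
Let $n\geq 3$, and let $d_1,\dots,d_m\geq 2$ be integers with sum $n+m+1$. Among the smooth complete intersections $X\subset\PP^{n+m}$ of these degrees there is a nonempty set, open in the Euclidean topology, on which the Ricci-flat K\"ahler metric in $c_1(\mathcal{O}_X(1))$ has a simple locally minimizing closed geodesic. The same is true of every Riemannian metric on such an $X$ that is sufficiently $C^0$-close to the Ricci-flat one.
\end{theorem}

These manifolds are simply connected and have holonomy $SU(n)$. By Bourguignon's theorem, the restriction $n\geq3$ is necessary. Iterating the construction gives many geodesics:

\begin{theorem}\label{many}
For every $n\geq 4$ and $N\geq1$, there is a nonempty open set of smooth hypersurfaces of degree $n+2$ in $\PP^{n+1}$ whose Ricci-flat metric has at least $N$ geometrically distinct locally minimizing closed geodesics.
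\end{theorem}

\begin{rmk}
The conjectures in \cite{GD} are stated for all Calabi-Yau manifolds, and include a growth rate for the number of geodesics on a fixed one. We make no claim about all members of a family or about this growth rate. We also do not show that our geodesics are nondegenerate.
\end{rmk}

Let us describe the mechanism for the quintic. Split the coordinates of $\PP^4$ as $(x,y)\in\mathbb{C}^2\times\mathbb{C}^3$, and for $T\gg1$ consider
\[
X_T=\{F(x,y)+e^{-3T}G(x)+e^{-2T}H(y)=0\},
\]
where $F$ has bidegree $(2,3)$ and $G,H$ are quintics. Most of $X_T$ is a long neck, a circle bundle over the product of an interval with the K3 surface $Y=\{F=0\}\subset\PP^1\times\PP^2$. We prove that along the neck the K\"ahler class induced on $Y$ runs through $c_1(\mathcal{O}(s,1-s))$, $0<s<1$, and that the squared length of the circle is asymptotically inversely proportional to the volume
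\[
V(s)=2(1-s)(1+2s)
\]
of this class. Since $V$ has an interior maximum at $s=\frac14$, the neck has a waist where a loop gets caught. Circle fibers over critical points are also the source of the geodesics in \cite{Ol}, but there the analog of $V$ is harmonic and has no local maximum.

Bounding the lengths of all competing loops from below requires pointwise control of the collapsing Ricci-flat metric. For this we use the strategy of Li-Tosatti \cite{LT}: compare the fiberwise extrema of the potential with functions on the base, unwrap the circles to prove a Harnack inequality at the scale of $Y$, and conclude with Savin's small perturbation theorem \cite{Sa}. In \cite{LT}, as in the gluing construction of Sun-Zhang \cite{SZ}, the classes on $Y$ are multiples of a single one. A smooth interior maximum of $V$ requires nonproportional classes, so our model is not an exact solution, and our test functions carry a corrector along $Y$, in the spirit of Evans \cite{Ev}. Also, \cite{LT} starts from the uniform convergence of potentials proved in \cite{Li2} for a different family. We replace both this input and the De Giorgi iteration of \cite{LT} by a global barrier, which is forced to touch the potential in any prescribed portion of the neck.

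\section{Setup}\label{set}
\subsection{The Calabi-Yau family}
Let $(M,\omega_M)$ be a compact K\"ahler manifold, with ample line bundles $\mathcal{L}_1,\dots,\mathcal{L}_m$ whose sum is $-K_M$. For Theorem \ref{main} $M$ is a point, and for Theorem \ref{many} we also need $M=\PP^1$. Write $d_j=a_j+b_j$ with integers $a_j,b_j\geq0$, and set
\[
a=\sum a_j,\qquad b=\sum b_j,\qquad n=\dim M+a+b-1-m.
\]
Let $F_j,G_j,H_j$ be polynomials in $(x,y)\in\mathbb{C}^a\times\mathbb{C}^b$ of bidegrees $(a_j,b_j)$, $(d_j,0)$, $(0,d_j)$, with coefficients in $H^0(M,\mathcal{L}_j)$. We take $G_j=0$ if $b_j=0$, and $H_j=0$ if $a_j=0$. Define
\[
X_T=\{F_j+e^{-b_jT}G_j+e^{-a_jT}H_j=0,\ 1\leq j\leq m\}\subset M\times\PP^{a+b-1},
\]
and let $X_\infty=\{F_1=\dots=F_m=0\}$ in the same space. We assume:
\begin{itemize}
\item[(A1)] The $F_j$ cut out transversally a connected $(n-1)$-fold $Y$ in $M\times\PP^{a-1}\times\PP^{b-1}$.
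\item[(A2)] The equations $F_j+G_j=0$ are transverse on $\{x\neq0\}$, and the equations $F_j+H_j=0$ are transverse on $\{y\neq0\}$.
\item[(A3)] $X_\infty$ meets $\{x=0\}\cup\{y=0\}$ in dimension less than $n$.
\end{itemize}
The cylinder $\mathcal{C}=X_\infty\cap\{x\neq0,y\neq0\}$ is a $\mathbb{C}^*$-bundle over $Y$. With $dd^c=\frac{i}{\pi}\partial\overline\partial$, put
\[
r=\log\frac{|x|}{|y|},\qquad \tau=\frac rT,\qquad \alpha=d^cr,\qquad \eta=dr\wedge\alpha,
\]
\[
\omega_1=\omega_M+dd^c\log|x|,\qquad \omega_2=\omega_M+dd^c\log|y|.
\]
Then $dd^cr=\omega_1-\omega_2$, and $\alpha$ has integral $1$ on each circle orbit in $\mathcal{C}$. If $p(t)=\frac12\log(1+e^{2t})$, the forms
\[
\ofs{\lambda}:=\omega_2+dd^c\,p(r-\lambda)=p'\omega_1+(1-p')\omega_2+p''\eta
\]
are cohomologous K\"ahler forms on $M\times\PP^{a+b-1}$, related by rescaling $x$.

The Poincar\'e residue gives holomorphic volume forms on $X_T$ and $\mathcal{C}$. Since $a=\sum a_j$, the one on $\mathcal{C}$ is $\mathbb{C}^*$-invariant. After normalizing by a constant, its measure is therefore $\nu\wedge\eta$, where $\nu$ is the Calabi-Yau probability measure of $Y$. Let $\mu_T$ be the corresponding measure on $X_T$.

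For a large fixed $R$, we divide $X_T$ into a neck $\{|r|\leq T-R\}$ and two ends. Writing $x=e^r\hat x$ with $|\hat x|=|y|=1$, the equations become
\[
F_j(\hat x,y)+e^{-b_j(T-r)}G_j(\hat x)+e^{-a_j(T+r)}H_j(y)=0.
\]
By (A1) and the implicit function theorem, the neck is identified with $\mathcal{C}\cap\{|r|\leq T-R\}$ by a diffeomorphism preserving $r$. Under this identification the complex structures, the forms $\omega_1,\omega_2,\alpha$, and the measures $\mu_T$ and $\nu\wedge\eta$ agree up to $O(e^{|r|-T})$, in every $C^k$ norm of the cylindrical metric $\omega_1+\omega_2+\eta$.

Next, substituting $e^Tx$ for $x$ turns the equations into $F_j+G_j+e^{-2a_jT}H_j=0$, compatibly with residues. By (A2), the end $\{r\geq T-R\}$ then converges smoothly to a compact part of $\{F_j+G_j=0\}$, and the other end is similar. Thus $X_T$ is smooth for large $T$, and connected by the Lefschetz theorem. Moreover $\mu_T(X_T)=2T+O(1)$, and for a uniform $c>0$,
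\begin{equation}\label{crude}
\begin{aligned}
(\omega_1+\omega_2)^{n-1}\wedge\eta&\geq c\mu_T&&\text{on }\{|r|\leq T-R\},\\
\ofs{\pm T}^n&\geq c\mu_T&&\text{on }\{\pm r\geq T-R\}.
\end{aligned}
\end{equation}

\subsection{Ricci-flat metrics}
For $0\leq s\leq 1$ let
\[
V(s)=\int_Y(s\omega_1+(1-s)\omega_2)^{n-1},\qquad W(s)=\int_0^sV,\qquad \kappa=\tfrac12W(1).
\]
For $0<s<1$, Yau's theorem gives K\"ahler metrics
\[
\omega_{Y,s}=s\omega_1+(1-s)\omega_2+dd^c\rho_s,\qquad \omega_{Y,s}^{n-1}=V(s)\nu,\qquad \int_Y\rho_s\,\nu=0,
\]
and $\rho_s$ is smooth in $s$ by the implicit function theorem.

Let $\ocy$ be the Ricci-flat metric on $X_T$ in the class $[\ofs{0}]$. We write
\[
\ocy=\omega_2+dd^c\vp,\qquad \vp-p(r)\in C^\infty(X_T).
\]
By (A1) and (A3), the cycle $X_\infty$ is the closure of $\mathcal{C}$, with multiplicity one. Hence the total volume of $\ocy$ is $\int_{\mathcal{C}}\ofs{0}^n=n\int_{\mathbb{R}}V(p')p''=2n\kappa$, and
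\begin{equation}\label{CMA}
\ocy^n=n\kappa_TT^{-1}\mu_T,\qquad\text{for a constant }\kappa_T=\kappa+O(T^{-1}).
\end{equation}

\subsection{Ansatz metrics}
Define an increasing homeomorphism $\sigma:[-1,1]\to[0,1]$ by $W(\sigma(\tau))=\kappa(\tau+1)$. It is smooth on $(-1,1)$, where
\begin{equation}\label{ode}
V(\sigma)\sigma'=\kappa.
\end{equation}
Our model on the neck is the Hermitian form
\[
\omega_T=\omega_{Y,\sigma(\tau)}+\frac{\kappa}{T\,V(\sigma(\tau))}\,\eta.
\]
This is a case of the generalized Calabi ansatz proposed by Li \cite{Li}; see also \cite{Ch} for nonproportional classes on noncompact manifolds. Sections \ref{sh}--\ref{sc} prove the following.

\begin{theorem}\label{neck}
Assume (A1)--(A3). For every compact interval $I\subset(-1,1)$,
\[
\lim_{T\to\infty}\ \sup_{\{\tau\in I\}}|\ocy-\omega_T|_{\omega_T}=0.
\]
\end{theorem}

\subsection{Local coordinates}
On $\{\tau\in I\}$ the difference between $X_T$ and $\mathcal{C}$ is $O(e^{-cT})$ with all derivatives, and we absorb it in the error terms. There $\omega_T$ is uniformly equivalent to
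\[
\oref=\omega_1+\omega_2+T^{-1}\eta.
\]
Let $z_1,\dots,z_{n-1}$ be local holomorphic functions on $M\times\PP^{a-1}\times\PP^{b-1}$ that restrict to coordinates on $Y$, from a fixed finite atlas. Let $w=\log(x_i/y_j)$, where $x_i,y_j$ do not vanish on the patch, so that $r-\mathrm{Re}\,w$ is a smooth function on the patch. As in \cite{LT}, we unwrap the circles by using the coordinates $(z,T^{-1/2}(w-w_0))$.

After a translation and a fixed dilation, these give holomorphic immersions of the ball $B_4\subset\mathbb{C}^n$ into $X_T$, centered at any given point, which we call \emph{charts}. In a chart, $\oref$ has bounded derivatives of all orders and is uniformly equivalent to the Euclidean form $\omega_E=dd^c|\cdot|^2$. Each chart is at most $CT^{1/2}$-to-one. We choose the dilation so that $r$ oscillates by at most $\frac{1}{10}T^{1/2}$ on each chart.

\begin{lemma}\label{ansatz}
Let $u\in C^\infty(I)$ with $u''>0$, and let $f\in C^\infty(I\times Y)$ be such that $\Theta_\tau=u'\omega_1+(1-u')\omega_2+dd^c_Yf$ is K\"ahler on $Y$ for all $\tau\in I$. Then $\chi=\omega_2+dd^c(Tu(\tau)+f)$ satisfies
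\[
\chi=\Theta_\tau+T^{-1}u''\eta+O(T^{-1/2}),\qquad
\chi^n=(1+O(T^{-1}))\,nT^{-1}u''\,\Theta_\tau^{n-1}\wedge\eta,
\]
in every $C^k$ norm in the charts, uniformly over compact families of $(u,f)$.
\end{lemma}
\begin{proof}
On $\mathcal{C}$, the form $\chi-\Theta_\tau-T^{-1}u''\eta$ equals
\[
T^{-1}f_\tau(\omega_1-\omega_2)+T^{-2}f_{\tau\tau}\,\eta+T^{-1}(d_Yf_\tau\wedge d^cr+dr\wedge d^c_Yf_\tau),
\]
where subscripts on $f$ denote derivatives. In the coframe $(dz,T^{-1/2}\partial r)$, the first two terms change the diagonal blocks by $O(T^{-1})$. The last term is off-diagonal and $O(T^{-1/2})$, so it enters the determinant only quadratically.
\end{proof}

When $0<u'<1$, we write
\[
\vp_u=Tu(\tau)+\rho_{u'(\tau)},\qquad \chi_u=\omega_2+dd^c\vp_u.
\]
In this case $\Theta_\tau=\omega_{Y,u'(\tau)}$. If $u''>0$, Lemma \ref{ansatz} and \eqref{CMA} give
\begin{equation}\label{ratio}
\chi_u^n=\left(\kappa^{-1}V(u')u''+O(T^{-1})\right)\ocy^n.
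\end{equation}

\section{Harnack inequality}\label{sh}
In this section we show that if an approximate solution touches $\vp$ from below, then the two are close on the entire level set of $r$ through the touching point. We begin with a local measure estimate of the type used in \cite{Sa,LT}.

\begin{lemma}\label{weak}
Given $\Lambda\geq1$ there is $c\in(0,1)$, and for each $\ve\in(0,1)$ there is $\ve'\in(0,1)$, with the following property. Let $\chi$ be a K\"ahler form on $B_4$ with $\Lambda^{-1}\omega_E\leq\chi\leq\Lambda\omega_E$, and let $v\geq0$ be smooth, with
\[
\chi+dd^cv>0,\qquad(\chi+dd^cv)^n\leq(1+\ve')\chi^n,\qquad\inf_{B_1}v\leq\ve'.
\]
Then $|\{v\leq\ve^2\}\cap B_\ve(q)|\geq c|B_\ve(q)|$ for all $q\in B_1$.
\end{lemma}
\begin{proof}
We first claim that $v(q_0)\leq\ve^2/(8\Lambda)$ for some $q_0\in\overline{B_{\ve/2}(q)}$. Suppose not. On the annulus $\ve/2\leq|z-q|\leq3$, the function $h=e^{-K|z-q|^2}-e^{-9K}$ satisfies $\mathrm{tr}_\chi dd^ch\geq c_1>0$ for $K$ large. Fix $0<t<\ve^2/(8\Lambda)$ so small that on the annulus
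\[
\chi+t\,dd^ch>0,\qquad(\chi+t\,dd^ch)^n\geq(1+c_1t/2)\chi^n.
\]
Here $K,c_1,t$ depend only on $n,\Lambda,\ve$. If $\ve'<c_1t/2$, then $v-th$ has no interior minimum, so $v\geq th$ on the annulus. Hence $v\geq t(e^{-4K}-e^{-9K})$ on $B_1$, which is a contradiction for $\ve'$ small.

Now let $\tilde v=v+\Lambda^{-1}|z-q_0|^2$ on $B_{\ve/2}(q_0)$, so that $\tilde v\geq\ve^2/(4\Lambda)$ on the boundary. For each $\xi\in\mathbb{R}^{2n}$ with $|\xi|<\ve/(4\Lambda)$, the function $\tilde v-\xi\cdot(z-q_0)$ attains its minimum in the interior. At the minimum point, $D\tilde v=\xi$, $D^2\tilde v\geq0$ and $v\leq\ve^2$. Since $0\leq dd^c\tilde v\leq\chi+dd^cv$ there, the determinant inequality for nonnegative Hessians (as in the Cheng-Yau argument in \cite{Bl}) gives
\[
\det D^2\tilde v\leq C(n)(\det\tilde v_{j\bar k})^2\leq C(n,\Lambda).
\]
By the area formula, these minimum points have measure at least $c(n,\Lambda)\ve^{2n}$.
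\end{proof}

Given $r_0$ with $r_0/T\in I$, let $S_k=\{|r-r_0|\leq kT^{1/2}\}\subset X_T$.

\begin{theorem}[Harnack inequality]\label{harnack}
Given $\Lambda\geq1$ and $\delta>0$, there is $\delta'>0$ such that the following holds for large $T$. Suppose that on $S_3$ we have $\ocy=\chi+dd^cv$, where
\[
\Lambda^{-1}\oref\leq\chi\leq\Lambda\oref,\qquad\ocy^n\leq(1+\delta')\chi^n,\qquad v\geq0.
\]
If $\min_{\{r=r_0\}}v=0$, then $\max_{\{r=r_0\}}v\leq\delta$.
\end{theorem}
\begin{proof}
The constants $c,C$ below do not depend on $\delta$, $\ve$ or $T$. The connected set $S_2$ is covered by the images of $B_{1/2}$ under a bounded number of charts with values in $S_3$, and $v$ vanishes in one of these images. If two of the images overlap, the conclusion of Lemma \ref{weak} in one chart, for a small radius $\ve$, gives $\inf_{B_1}v\leq\ve^2$ in the other. Applying the lemma a bounded number of times, we see that for any given $\ve$, if $\delta'$ is small enough, then in all these charts
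\begin{equation}\label{dense}
|\{v\leq\ve^2\}\cap B_\ve(q)|\geq c|B_\ve(q)|\qquad\text{for all }q\in B_1.
\end{equation}

Next we prove that $v\leq C$ on $S_1$. Apply \eqref{dense} with $\ve=\frac12$ in a chart meeting $\{r=r_0+\frac32T^{1/2}\}$. The chart is at most $CT^{1/2}$-to-one, and its Lebesgue measure is comparable to $T^{-1}\mu_T$. So $\{v\leq1\}$ has $\mu_T$-measure at least $cT^{1/2}$ in its image. By the pigeonhole principle there is $\lambda$, with $T^{1/2}\leq\lambda-r_0\leq2T^{1/2}$, such that
\begin{equation}\label{piece}
\mu_T(\{v\leq1\}\cap\{|r-\lambda|\leq1\})\geq c.
\end{equation}
Equip $P=\{|r-\lambda|\leq2\}$ with the metric $\ofs{\lambda}$. As $T\to\infty$, it converges smoothly to the compact connected manifold with boundary $(\mathcal{C}\cap\{|r|\leq2\},\ofs{0})$. Its Laplacian satisfies $\Delta v=\mathrm{tr}\,\ocy-\mathrm{tr}\,\chi$. Here $0\leq\mathrm{tr}\,\chi\leq C$, while $\int_{X_T}\ocy\wedge\ofs{\lambda}^{n-1}=2n\kappa$. Hence
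\[
\Delta v\geq-C,\qquad\|\Delta v\|_{L^1(P)}\leq C.
\]
Let $h\geq0$ be the harmonic function on $P$ that equals $v$ on $\partial P$. Green's formula gives $v\leq h+C$ and $\|v-h\|_{L^1(P)}\leq C$. By \eqref{piece}, $h\leq C$ at some point of $\{|r-\lambda|\leq1\}$, and then on all of this set by the classical Harnack inequality. Thus $v\leq C$ on $\{r=\lambda\}$.

The same argument gives such a level set on the other side of $S_1$. Between the two we have $\mathrm{tr}_\chi dd^cv\geq-n$, and
\[
\mathrm{tr}_\chi dd^c\,\frac{(r-r_0)^2}{T}=2\,\mathrm{tr}_\chi(T^{-1}\eta)+O(T^{-1/2})\geq c.
\]
The maximum principle for $v+C(r-r_0)^2/T$ now gives $v\leq C$ on $S_1$.

Finally, take one of our charts that meets $\{r=r_0\}$. It lies in $S_1$, and $v+C|z-q|^2$ is subharmonic in it. The mean value inequality and \eqref{dense} give
\[
v(q)\leq(1-c)\sup_{B_\ve(q)}v+C\ve^2,\qquad q\in B_1.
\]
Iterating, we obtain $\sup_{B_{1/2}}v\leq C(1-c)^{\lfloor1/(2\ve)\rfloor}+C\ve^2$. We choose $\ve$ so that this is at most $\delta$, and then choose $\delta'$.
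\end{proof}

\section{A global barrier argument}\label{sb}
We now produce touching points. The barrier is a strict subsolution on all of $X_T$ outside a prescribed portion of the neck, and almost a solution inside it.

\begin{proposition}\label{touch}
Let $J$ be an open interval with $\overline J\subset(-1,1)$, and let $\delta>0$. For all large $T$ there are $\tau_0\in J$ and $u\in C^\infty([-1,1])$, with $0<u'<1$ and $|u'-\sigma|\leq\delta$, such that
\[
|\vp-\vp_u|\leq\delta\ \text{ on }\{\tau=\tau_0\},\qquad \vp\geq Tu(\tau)-C'\ \text{ on }\{|\tau|\leq1\},
\]
where $C'$ is independent of $T$.
\end{proposition}
\begin{proof}
We will choose, in this order, a small $\theta>0$, a large $A$, a small $\ve\in(0,\theta)$ and a large $T$. If $\ve$ is small, there is $0\leq h\in C^\infty_c(\mathbb{R})$ with $\int h\leq2\kappa+3\theta$, such that
\[
h\geq\kappa+\theta\ \text{ on }[-1,1],\ \text{ with equality for }|\tau|\leq1-3\ve,
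\]
and $h\geq A\max_{[0,1]}V$ for $1-2\ve\leq|\tau|\leq1$. Fix $0\leq h_J\in C_c^\infty(J)$ with integral $1$, and define $s(\tau)$ by
\[
W(s(\tau))=W(\theta)+\int_{-\infty}^\tau(h-\lambda h_J),\qquad\lambda=\int h-W(1-\theta)+W(\theta).
\]
Since $W(1)=2\kappa$, we have $\lambda=O(\theta)$. So for small $\theta$ the function $s$ is smooth and nondecreasing, and equals $\theta$ near $-\infty$ and $1-\theta$ near $+\infty$. It satisfies
\begin{equation}\label{sprop}
\begin{gathered}
V(s)s'\geq\kappa+\theta\ \text{ on }[-1,1]\setminus J,\qquad V(s)s'=\kappa+O(\theta)\ \text{ near }\overline J,\\
s'\geq A\ \text{ for }1-2\ve\leq|\tau|\leq1.
\end{gathered}
\end{equation}
Also $W(s)-W(\sigma)=O(\theta)$ on $[-1,1]$, so $s\to\sigma$ uniformly there as $\theta\to0$. The $O(\theta)$ bounds do not depend on $A$ or $\ve$.

Let $u$ be a primitive of $s$. Let $0\leq\beta\leq1$ be a cutoff function supported in $|\tau|<1-\ve$ and equal to $1$ for $|\tau|\leq1-2\ve$. Define
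\[
\vp^-=Tu(\tau)+\theta\,p(r-T)+\theta\,p(-r-T)+\beta(\tau)\rho_{s(\tau)},\qquad\chi=\omega_2+dd^c\vp^-.
\]
Because of the values of $s$ near $\pm\infty$, the function $\vp^--p(r)$ extends smoothly across $\{x=0\}$ and $\{y=0\}$. Off the support of $\beta$, the identity $p(-t)=p(t)-t$ gives
\begin{equation}\label{sum}
\chi=\theta(\ofs{T}+\ofs{-T})+(s-\theta)\omega_1+(1-\theta-s)\omega_2+T^{-1}s'\eta,
\end{equation}
a sum of semipositive forms. For $|\tau|\leq1-\ve$, the two terms of $\vp^-$ involving $p$ are exponentially small in $T$, with all derivatives.

We claim that $\chi>0$ and $\chi^n>\ocy^n$ outside $\{\tau\in J\}$. There are four regions to consider. Below, $c_\theta>0$ depends on $\theta$ but not on $A$, $\ve$ or $T$.

\begin{itemize}
\item[(a)] If $|r|\geq T-R$, then \eqref{sum} and \eqref{crude} give $\chi^n\geq c\theta^n\mu_T$. By \eqref{CMA}, this exceeds $\ocy^n$ for large $T$.
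\item[(b)] If $(1-\ve)T\leq|r|\leq T-R$, then $\ofs{T}\geq\frac12\omega_2$ and $\ofs{-T}\geq\frac12\omega_1$. Hence $\chi\geq\frac\theta2(\omega_1+\omega_2)+AT^{-1}\eta$, and \eqref{crude} gives $\chi^n\geq c_\theta AT^{-1}\mu_T$.
\item[(c)] If $1-2\ve\leq|\tau|\leq1-\ve$, we apply Lemma \ref{ansatz} with
\[
\Theta_\tau=(1-\beta)(s\omega_1+(1-s)\omega_2)+\beta\,\omega_{Y,s}\geq c_\theta(\omega_1+\omega_2),
\]
where the bound holds because $\theta\leq s\leq1-\theta$. For large $T$, we get $\chi>0$ and again $\chi^n\geq c_\theta AT^{-1}\mu_T$.
\item[(d)] If $|\tau|\leq1-2\ve$ and $\tau\notin J$, the claim follows for large $T$ from Lemma \ref{ansatz}, \eqref{ratio} and \eqref{sprop}.
\end{itemize}
Taking $A=2n\kappa/c_\theta$ settles (b) and (c), and proves the claim.

The smooth function $v=\vp-\vp^-$ attains its minimum on $X_T$, and after adding a constant to $u$ this minimum is zero. At a minimum point $\ocy\geq\chi$, so by the claim this point lies on $\{\tau=\tau_0\}$ for some $\tau_0\in J$. The lower bound for $\vp$ follows from $v\geq0$.

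Near $\{\tau\in\overline J\}$, Lemma \ref{ansatz} and \eqref{sprop} show that for large $T$ the form $\chi$ is equivalent to $\oref$, with a constant $\Lambda$ independent of $\theta$. By \eqref{ratio}, we also have $\ocy^n\leq(1+O(\theta))\chi^n$ there. If $\theta$ is small enough, Theorem \ref{harnack} gives $0\leq v\leq\delta/2$ on $\{\tau=\tau_0\}$. Since $\vp^--\vp_u$ is exponentially small on this set, we are done.
\end{proof}

\section{Metric convergence on the neck}\label{sc}
We use the following case of Savin's theorem \cite[Theorem 1.1]{Sa}. Let $\chi$ be a K\"ahler form on $B_2$ with $\chi\geq\Lambda^{-1}\omega_E$ and $\|\chi\|_{C^3}\leq\Lambda$. There is $\ve_1(n,\Lambda)>0$ such that every smooth $\psi$ with
\[
\chi+dd^c\psi>0,\qquad(\chi+dd^c\psi)^n=\chi^n,\qquad|\psi|\leq\ve_1
\]
satisfies $\|\psi\|_{C^{2,1/2}(B_1)}\leq C(n,\Lambda)$. By interpolation, $\|\psi\|_{C^2(B_1)}\leq C\|\psi\|_{L^\infty}^{1/5}$.

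\begin{proof}[Proof of Theorem \ref{neck}]
Let $\delta>0$ be small. The constants $c,C,K$ below do not depend on $\delta$ or $T$. Cover $I$ by finitely many intervals $[\bar\tau-\delta,\bar\tau+\delta]$ with $\bar\tau\in I$, and fix one of them. Apply Proposition \ref{touch} to
\[
J_1=(\bar\tau-3\delta,\bar\tau-2\delta),\qquad J_2=(\bar\tau+2\delta,\bar\tau+3\delta),
\]
obtaining points $\tau_1,\tau_2$ and functions $u_1,u_2$. Evaluating each lower bound for $\vp$ on the other level set gives
\[
u_2(\tau_2)\geq u_1(\tau_2)-o(1),\qquad u_1(\tau_1)\geq u_2(\tau_1)-o(1)
\]
as $T\to\infty$. Since $|u_i'-\sigma|\leq\delta$, it follows that for large $T$,
\[
\Big|u_2(\tau_2)-u_1(\tau_1)-\int_{\tau_1}^{\tau_2}\sigma\Big|\leq2\delta(\tau_2-\tau_1).
\]
As $\sigma'\geq c$, the intermediate value theorem gives a number $|\lambda|\leq C\delta$ and a function $u$ with
\[
u'(\tau)=\sigma(\tau+\lambda),\qquad u(\tau_i)=u_i(\tau_i),\quad i=1,2.
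\]
Then $\psi=\vp-\vp_u$ satisfies $|\psi|\leq C\delta$ on $\{\tau=\tau_1\}\cup\{\tau=\tau_2\}$. Moreover, by \eqref{ode}, \eqref{ratio} and Lemma \ref{ansatz},
\begin{equation}\label{near}
\chi_u^n=(1+O(T^{-1}))\,\ocy^n,\qquad\chi_u=\omega_T+O(\delta+T^{-1/2}),
\end{equation}
in every $C^k$ norm in the charts, with constants independent of $\delta$.

On $\{\tau_1\leq\tau\leq\tau_2\}$, let $h=K(\tau-\tau_1)(\tau_2-\tau)$. Then
\[
dd^ch=KT^{-1}\left(-2T^{-1}\eta+(\tau_1+\tau_2-2\tau)(\omega_1-\omega_2)\right).
\]
With respect to $\chi_u$, this form has norm at most $CK/T$ and, for small $\delta$, trace at most $-cK/T$. If we fix $K$ large, then for large $T$ the forms $\chi_u\pm dd^ch$ are positive, and
\[
(\chi_u+dd^ch)^n<\ocy^n<(\chi_u-dd^ch)^n.
\]
So $\psi-h$ has no interior maximum and $\psi+h$ has no interior minimum. Since $0\leq h\leq9K\delta^2$, we conclude that $|\psi|\leq C\delta$ on all of $\{\tau_1\leq\tau\leq\tau_2\}$.

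Take a chart centered at a point with $|\tau-\bar\tau|\leq\delta$. By \eqref{near} and the implicit function theorem, the Dirichlet problem $(\chi_u+dd^c\xi)^n=\ocy^n$ on $B_2$, $\xi|_{\partial B_2}=0$, has a solution with $\|\xi\|_{C^5}=O(T^{-1})$. Savin's theorem applies to $\psi-\xi$, with background form $\chi_u+dd^c\xi$. Together with \eqref{near}, it gives $|\ocy-\omega_T|\leq C\delta^{1/5}$ on $B_1$ for large $T$. As $\delta$ is arbitrary, the theorem follows.
\end{proof}

\section{Closed geodesics}
\subsection{Trapping a loop}
Let $(X,g)$ be a compact Riemannian manifold, and let $\mathcal{P}_L$ be the space of Lipschitz loops of length at most $L$, with the uniform topology. By Stokes' theorem, the integral of a smooth $1$-form is continuous on $\mathcal{P}_L$. We call $\mathcal{T}\subset\mathcal{P}_L$ a \emph{trap} if it is open and closed in $\mathcal{P}_L$, is invariant under reparametrization, contains no constant loop, and contains a loop of length less than $L$.

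\begin{lemma}\label{traplem}
If $\mathcal{T}$ is a trap and $g'$ is sufficiently $C^0$-close to $g$, then the $g'$-length attains its minimum on $\mathcal{T}$, at a locally minimizing closed geodesic of $g'$.
\end{lemma}
\begin{proof}
A constant speed minimizer $\gamma$ exists by Arzel\`a-Ascoli and the lower semicontinuity of length. Since $\mathcal{T}$ contains a loop of $g$-length less than $L$, if $g'$ is close to $g$ then every loop that is $g'$-shorter than $\gamma$ belongs to $\mathcal{P}_L$. If such a loop were uniformly close to $\gamma$, it would lie in $\mathcal{T}$, which is impossible.
\end{proof}

By Theorem \ref{neck}, over compact subintervals of $(-1,1)$ the Ricci-flat Riemannian metric of $X_T$ agrees, up to a factor $1+o(1)$, with
\begin{equation}\label{riem}
g_{Y,\sigma(\tau)}+\ell(\tau)^2\left(\alpha^2+\frac{dr^2}{4\pi^2}\right),\qquad\ell(\tau)^2=\frac{2\pi\kappa}{T\,V(\sigma(\tau))}.
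\end{equation}

\begin{proposition}\label{trap}
Assume (A1)--(A3), and that $\max_{[0,1]}V>\max(V(0),V(1))$. Then for large $T$, $(X_T,\ocy)$ has a trap consisting of loops $\gamma$ in the neck, of length $O(T^{-1/2})$, with $\int_\gamma\alpha=1+o(1)$. The geodesics given by Lemma \ref{traplem} are simple.
\end{proposition}
\begin{proof}
Let $V$ attain its maximum at $s_*=\sigma(\tau_*)$. Choose $I=[\tau_-,\tau_+]\subset(-1,1)$ around $\tau_*$, and $0<\delta<1$, with $\ell(\tau_\pm)\geq(1+2\delta)\ell(\tau_*)$. This condition does not depend on $T$. Set $L=(1+\delta)\ell(\tau_*)$ and
\[
\mathcal{T}=\Big\{\gamma\in\mathcal{P}_L\ :\ \gamma\subset\{\tau\in I\},\ \int_\gamma\alpha\geq\tfrac12\Big\}.
\]
This set is closed and contains no constant loop. It contains the circle orbits in $\{\tau=\tau_*\}$, which have length $(1+o(1))\ell(\tau_*)<L$.

Let $\gamma\in\mathcal{P}_L$ meet $\{\tau\in I\}$. By \eqref{riem}, $\tau$ oscillates by $O(T^{-1})$ along $\gamma$, and the projection of $\gamma$ to $Y$ has length $O(T^{-1/2})$. Over a small ball in $Y$, the form $\alpha$ is the sum of $d\,\mathrm{Im}\,w/2\pi$ and a bounded $1$-form on $Y$. Therefore
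\begin{equation}\label{integer}
\int_\gamma\alpha\in\mathbb{Z}+O(T^{-1/2}),\qquad L\geq(1-o(1))\,\ell(\tau)\int_\gamma\alpha,
\end{equation}
where $\tau$ is evaluated at any point of $\gamma$. For $\gamma\in\mathcal{T}$, this shows that $\int_\gamma\alpha=1+o(1)$ and that $\gamma$ avoids $\{\tau=\tau_\pm\}$. Hence $\mathcal{T}$ is open in $\mathcal{P}_L$, and it is a trap.

A minimizer with a double point would split into two shorter loops. By \eqref{integer} one of them would lie in $\mathcal{T}$, so minimizers are simple.
\end{proof}

\subsection{Complete intersections}
\begin{proof}[Proof of Theorem \ref{main}]
In a smooth polarized family, the Ricci-flat metric varies smoothly by the implicit function theorem. By Lemma \ref{traplem}, it thus suffices to find $(a_j,b_j)$ for which Proposition \ref{trap} applies, with $M$ a point and $F_j,G_j,H_j$ general. Note that $\sum(d_j-2)=n+1-m$.

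Suppose first that $m\leq n-1$. We may assume that $d_1\geq3$, and we take
\[
(a_1,b_1)=(2,d_1-2),\qquad(a_j,b_j)=(1,d_j-1)\ \text{ for }j\geq2.
\]
Then $a=m+1$ and $b=n$. Conditions (A1) and (A2) follow from the Bertini and Lefschetz theorems, and (A3) holds because $\{x=0\}=\PP^{n-1}$ and $\{y=0\}=\PP^m$. Computing in $\PP^m\times\PP^{n-1}$, we find
\[
V(s)=\sum_{i=0}^{n-1}\binom{n-1}{i}A_i\,s^i(1-s)^{n-1-i},\qquad\sum_iA_it^i=\prod_j(a_j+b_jt).
\]
The ratio $A_1/A_0=\sum b_j/a_j$ equals $n/2$ if $m=1$, and is at least $3/2$ if $m\geq2$. Since $n\geq3$, we get $V'(0)=(n-1)(A_1-A_0)>0$. If $m<n-1$, then $V(1)=A_{n-1}=0$. If $m=n-1\geq2$, then $1\leq b_j\leq2$ for all $j$, so $A_{n-2}/A_{n-1}=\sum a_j/b_j>1$ and $V'(1)<0$. In both cases, neither endpoint is a maximum point of $V$.

Suppose now that $m\geq n$. We may assume that $d_1=d_2=2$. Take $(a_j,b_j)=(2,0)$ for $j=1,2$, and $(a_j,b_j)=(0,d_j)$ for $j\geq3$. Then $Y$ is the product of an elliptic curve in $\PP^3$ and a smooth complete intersection of dimension $n-2\geq1$. These two factors are the intersections of $X_\infty$ with $\{y=0\}$ and $\{x=0\}$. So (A1) and (A3) hold, and (A2) follows from Bertini's theorem. Here $V(s)$ is a positive multiple of $s(1-s)^{n-2}$, so Proposition \ref{trap} applies again.
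\end{proof}

\subsection{Many geodesics}
To prove Theorem \ref{many}, we arrange that $Y$ itself has a trap. We then use loops that go once around the waist of $Y$ and $k$ times around the circle of $X_T$.

\begin{proof}[Proof of Theorem \ref{many}]
We use the family above with $m=1$, so that $Y=\{F=0\}$ has bidegree $(2,n)$ in $\PP^1\times\PP^{n-1}$. For any smooth such $Y$, conditions (A1)--(A3) hold for general $G,H$. The polynomial $V$ does not depend on $F$. Let $s_*=\sigma(\tau_*)\in(0,1)$ be a maximum point.

To choose $Y$, we apply the construction of Section \ref{set} in dimension $n-1$, and mark its objects with a hat. Take $M=\PP^1$, $\mathcal{L}_1=\mathcal{O}(2)$, $\int_M\omega_M=\lambda:=s_*/(1-s_*)$, and bidegree $(2,n-2)$. Then $\hat Y\subset\PP^1\times\PP^1\times\PP^{n-3}$ has tridegree $(2,2,n-2)$. Conditions (A1) and (A2) hold for general data, and (A3) holds because $\max(2,n-2)<n-1$. With $q=n-3\geq1$, expanding the intersection number gives
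\[
\hat V(s)=(q+1)(1-s)^{q-1}\big(2(s+\lambda)(1-s)+q(q+1)\lambda s\big).
\]
If $q=1$, this is $4(\lambda+s(1-s))$. If $q\geq2$, then $\hat V(1)=0$ and $\hat V'(0)=(q+1)(2+\lambda q(q-1))>0$. So Proposition \ref{trap} applies.

We fix $\hat T$ large and set $Y=\hat X_{\hat T}$. Its Ricci-flat metric is a multiple of $\omega_{Y,s_*}$. Thus $(Y,g_{Y,s_*})$ has a trap $\hat{\mathcal{T}}\subset\mathcal{P}_{\hat L}$, containing a loop $\gamma_0$ of length $L_0<\hat L$. From now on only $T$ varies.

On the neck of $Y$ there is a linear projection to $\PP^1\times\PP^{n-3}$. The bundle $\mathcal{C}\to Y$ is associated with $\mathcal{O}(-1,1)$, so over this neck it is pulled back under the projection. Each loop of $\hat{\mathcal{T}}$ projects into a small convex ball of $\PP^1\times\PP^{n-3}$, over which the bundle is trivial. Hence every loop $\gamma$ in $\mathcal{C}$ whose projection $\gamma_Y$ lies in $\hat{\mathcal{T}}$ has a winding number $\mathrm{wind}(\gamma)\in\mathbb{Z}$. It is independent of the ball and of the trivialization, it is locally constant, and
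\[
\int_\gamma\alpha=\mathrm{wind}(\gamma)+O(1).
\]

Fix $L_0<L_1<L_2<\hat L$. Choose $I=[\tau_-,\tau_+]$ around $\tau_*$ so small that
\begin{equation}\label{close}
g_{Y,s_*}\leq(\hat L/L_2)^2\,g_{Y,\sigma(\tau)}\quad\text{for $\tau$ near $I$},
\end{equation}
and $V(\sigma(\tau_\pm))<V(s_*)$. Then choose $K_0$ with
\begin{equation}\label{K0}
K_0^2\left(\frac{V(s_*)}{V(\sigma(\tau_\pm))}-1\right)>L_1^2.
\end{equation}
For each integer $k$ such that $K:=k\ell(\tau_*)\in[K_0,2K_0]$, set $L^2=K^2+L_1^2$, and consider the following set of loops in $X_T$:
\[
\mathcal{T}_k=\{\gamma\in\mathcal{P}_L\ :\ \gamma\subset\{\tau\in I\},\ \gamma_Y\in\hat{\mathcal{T}},\ \mathrm{wind}(\gamma)=k\}.
\]

We claim that for large $T$ all these sets are traps. They are closed and contain no constant loops. Parametrize $\gamma_0$ with constant speed, and lift it to a loop $\gamma$ in $\{\tau=\tau_*\}$ with winding number $k$ and with $\alpha(\dot\gamma)$ constant. By \eqref{riem}, its squared length is $K^2+L_0^2+o(1)<L^2$.

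To prove openness, let $\gamma\in\mathcal{P}_L$ be equal or sufficiently close to a loop of $\mathcal{T}_k$. Then $\int_\gamma\alpha=k+O(1)$, and $\tau$ oscillates by $O(T^{-1/2})$ along $\gamma$. Let $L_h$ be the length of $\gamma$ measured by the first term of \eqref{riem}. Minkowski's inequality gives
\[
L_h^2+K^2\,\frac{V(s_*)}{V(\sigma(\tau))}\leq K^2+L_1^2+o(1)
\]
at every point of $\gamma$. By \eqref{K0}, $\gamma$ avoids $\{\tau=\tau_\pm\}$. Also $L_h\leq L_2$, so $\gamma_Y\in\mathcal{P}_{\hat L}$ by \eqref{close}. Since $\hat{\mathcal{T}}$ is open in $\mathcal{P}_{\hat L}$ and the winding number is locally constant, we conclude that $\gamma\in\mathcal{T}_k$. This proves the claim.

Lemma \ref{traplem} now gives a locally minimizing closed geodesic $\gamma_k\in\mathcal{T}_k$ for each $k$, for the Ricci-flat metric and for all nearby metrics. The integral of $\hat\alpha$ over its projection to $Y$ is close to $1$. By \eqref{integer}, applied in $Y$, it follows that $\gamma_k$ is not a multiple cover. The sign of this integral fixes the orientation of $\gamma_k$. Since their winding numbers differ, the $\gamma_k$ are geometrically distinct. There are at least $cT^{1/2}$ of them, which exceeds $N$ for large $T$.
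\end{proof}

\begin{thebibliography}{99}
\bibitem{Bl} Z. B\l ocki, \emph{On uniform estimate in Calabi-Yau theorem}, Sci. China Ser. A \textbf{48} (2005), suppl., 244--247.
\bibitem{Bo} J.-P. Bourguignon, \emph{Sur les g\'eod\'esiques ferm\'ees des vari\'et\'es quaternioniennes de dimension 4}, Math. Ann. \textbf{221} (1976), 153--165.
\bibitem{BY} J.-P. Bourguignon, S.-T. Yau, \emph{Sur les m\'etriques riemanniennes \`a courbure de Ricci nulle sur le quotient d'une surface K3}, C. R. Acad. Sci. Paris S\'er. A \textbf{277} (1973), 1175--1177.
\bibitem{Ch} Y. Chen, \emph{Calabi-Yau metrics of Calabi type with polynomial rate of convergence}, arXiv preprint, 2024.
\bibitem{Ev} L.C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{111} (1989), 359--375.
\bibitem{GD} P. Gao, M.R. Douglas, \emph{Geodesics on Calabi-Yau manifolds and winding states in nonlinear sigma models}, arXiv:1301.1687.
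\bibitem{Li} Y. Li, \emph{Metric SYZ conjecture and non-Archimedean geometry}, Duke Math. J. \textbf{172} (2023).
\bibitem{Li2} Y. Li, \emph{Intermediate complex structure limit for Calabi-Yau metrics}, Invent. Math. \textbf{240} (2025).
\bibitem{LT} Y. Li, V. Tosatti, \emph{Generic regularity of intermediate complex structure limits}, arXiv preprint, November 2025.
\bibitem{Ly} J.O. Lye, \emph{Geodesics on a K3 surface near the orbifold limit}, arXiv:2209.04814.
\bibitem{Ol} G. Oliveira, \emph{Electrostatics and geodesics on K3 surfaces}, arXiv:2302.08354.
\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.
\bibitem{SZ} S. Sun, R. Zhang, \emph{Complex structure degenerations and collapsing of Calabi-Yau metrics}, arXiv:1906.03368.
\bibitem{Ya} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.
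\end{thebibliography}

\end{document}
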